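\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\p{\mathbb{P}}
\def\cM{\mathcal{M}}
\def\cE{\mathcal{E}}
\def\cQ{\mathcal{Q}}
\def\un{\underline{n}}
\def\uw{\underline{w}}
\def\e{\varepsilon}
\def\hcrit{h_{\mathrm{crit}}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Length rigidity and transversality for long cycles of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

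\begin{abstract}
We prove that a complex rational map of degree $d$ which is not a flexible Latt\`es map is determined, up to finitely many conjugacy classes, by the absolute values of the multipliers of any $4d-4$ cycles of large period. This number is optimal. We also prove that the conditions prescribing arbitrary non-zero multipliers to long cycles are transverse, except at flexible Latt\`es maps and at finitely many other conjugacy classes. The proofs combine the equidistribution of periodic points over function fields with a mass estimate for invariant quadratic differentials.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

McMullen \cite{Mc} showed that, apart from flexible Latt\`es maps, a rational map of degree $d\ge2$ is determined up to finitely many conjugacy classes by the multipliers of all its cycles. Ji and Xie \cite{JX} reached the same conclusion from the \emph{lengths} of all cycles, the length of a cycle being the absolute value of its multiplier. Their theorem does not say how many lengths are needed, nor which ones. The moduli space $\cM_d=\Rat_d/\mathrm{PGL}_2$ has real dimension $4d-4$, so fewer than $4d-4$ lengths cannot suffice.

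We show that $4d-4$ lengths do suffice, and that the cycles can be chosen freely once their periods exceed a constant depending only on $d$. Throughout the paper a period is an exact period, and \emph{non-Latt\`es} means ``not a flexible Latt\`es map''.

\begin{Theorem}\label{thm:length}
For every $d\ge2$ there is an integer $N(d)$ with the following property. Fix integers $n_1,\ldots,n_{4d-4}\ge N(d)$ and real numbers $\ell_1,\ldots,\ell_{4d-4}\ge0$. Then, up to conjugacy, only finitely many non-Latt\`es rational maps of degree $d$ have distinct cycles $O_1,\ldots,O_{4d-4}$ such that $O_j$ has period $n_j$ and length $\ell_j$.
\end{Theorem}

The lengths are arbitrary, and so are the ratios between the periods. This distinguishes the theorem from results on generic maps, such as the algebraic independence of the multipliers of any $2d-2$ cycles of which at most $d$ are fixed points, due to Gorbovickis \cite{G1,G2}, or the reconstruction of a generic map from its multipliers of periods one and two, due to Zhang \cite{Z}. The proof has an arithmetic consequence.

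\begin{Corollary}
A map as in Theorem~\ref{thm:length} is conjugate to a map defined over a finite extension of $\Q(\ell_1,\ldots,\ell_{4d-4})$. In particular, a non-Latt\`es map which is not conjugate to an element of $\bar\Q(z)$ has at most $4d-5$ cycles of period $\ge N(d)$ and algebraic length.
\end{Corollary}

For the field generated by all the lengths of a map, see \cite{JXZ,ML}.

\medskip

The second problem we treat is the transversality of multipliers. For non-repelling cycles it is known from the work of Epstein \cite{E} and Levin \cite{Le}. Their arguments rest on a comparison of masses in which each repelling cycle contributes a term of the wrong sign. Transversality can indeed fail for such cycles: already in the family $z^2+c$ the multipliers have many critical points, see \cite{FG}.

Given $\un=(n_1,\ldots,n_p)$ and $\uw=(w_1,\ldots,w_p)$, put $|\un|=\sum n_j$. Consider the space of pairs formed by a map $f\in\Rat_d$ and $|\un|$ distinct points $z_{j,i}\in\p^1$, where $1\le j\le p$ and $i\in\Z/n_j\Z$. Let $\Per(\un,\uw)$ be the subscheme defined, in any coordinate where these points are finite, by
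\begin{equation}\label{eq:per}
f(z_{j,i})=z_{j,i+1},\qquad \prod_i f'(z_{j,i})=w_j .\tag{$*$}
\end{equation}

\begin{Theorem}\label{thm:trans}
The integer $N(d)$ can be chosen so that the following holds. Let $1\le p\le 2d-2$, let $n_1,\ldots,n_p\ge N(d)$ and let $\uw\in(\C^*)^p$. There is a finite set $\Sigma\subset\cM_d$ such that the $|\un|+p$ equations \eqref{eq:per} have linearly independent differentials at every point of $\Per(\un,\uw)$ where $f$ is non-Latt\`es and $[f]\notin\Sigma$.
\end{Theorem}

Thus $\Per(\un,\uw)$ is smooth of the expected dimension $2d+1-p$ away from the Latt\`es locus and finitely many conjugacy classes, however large the multipliers are.

\medskip

Theorem~\ref{thm:length} follows from a statement on degenerations. Let $B$ be an irreducible smooth projective complex curve and $K=\C(B)$. A \emph{family} is an element $f\in K(z)$ of degree $d$. It specializes to $f_t\in\Rat_d$ for all but finitely many $t\in B$. We call it \emph{admissible} if the $f_t$ represent infinitely many non-Latt\`es conjugacy classes. A \emph{marked cycle} is a cycle of $f$ in $\p^1(K)$; its multiplier is a rational function on $B$.

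Favre \cite{F} proved that near a point of $B$, either every multiplier stays bounded or the multipliers of most cycles blow up. We need to control prescribed cycles instead.

\begin{Theorem}\label{thm:blow}
For all $d\ge2$ and $p\ge1$ there is an integer $N(d,p)$ with the following property. Given an admissible family and $p$ distinct marked cycles of periods $\ge N(d,p)$, there is a point of $B$ at which all but at most $2d-3$ of the $p$ multipliers have a pole.
\end{Theorem}

The number $2d-3$ is optimal, since that many multipliers can be kept constant along a curve. Theorems~\ref{thm:trans} and~\ref{thm:blow} need some condition on the periods. For instance, when $P$ ranges over cubic polynomials with simple roots, the four fixed points of $z-P/(2P')$ have multipliers $\frac12,\frac12,\frac12,\frac65$.

\medskip

The proofs have three steps. A marked cycle is a set of points of canonical height zero over $K$, so a long cycle is nearly equidistributed at most places of $K$. In Sections~\ref{sec:local} and~\ref{sec:global} we find one place where this holds for all the marked cycles and where the Lyapunov exponent is large. The energy method we use comes from Favre and Rivera-Letelier \cite{FRL} and Baker \cite{Ba}, and a similar choice of places appears in Looper's work \cite{Lo}. Uniformity in the family is provided by Ingram's lower bound for the critical height \cite{I}, which depends on McMullen's theorem.

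At such a place, a cycle whose multiplier stays bounded must pass very close to a critical point. We show in Section~\ref{sec:trap} that it then lies in a cycle of small disks containing no other marked point. In the terminology of Kiwi \cite{K}, it becomes a fixed point of a polynomial rescaling limit.

Finally, as in \cite{E,Le}, a linear relation between differentials of multipliers gives an invariant quadratic differential. Epstein's comparison bounds the cancellation in its push-forward by a finite quantity. We prove in Section~\ref{sec:quad} that a polynomial rescaling limit forces infinite cancellation. The sign of that quantity is therefore irrelevant, and repelling cycles can be allowed. The three theorems are deduced in Section~\ref{sec:proofs}.

We do not obtain an explicit value of $N(d)$, and we do not know whether Theorem~\ref{thm:length} holds without any condition on the periods.

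\section{At a place of a function field.}\label{sec:local}

We may always replace $B$ by a finite cover and conjugate $f$ by an element of $\mathrm{PGL}_2(K)$. We assume that the critical points of $f$ lie in $\p^1(K)$, and $\sum_c$ denotes the sum over these $2d-2$ points, counted with multiplicity. In Sections~\ref{sec:local}--\ref{sec:trap}, the constants $C$ and those implied by $O(\cdot)$ depend only on the degree.

\subsection{Basics.}
A point $v\in B$ defines the absolute value $|\cdot|=e^{-\ord_v}$ on $K$. Let $\C_v$ be the completed algebraic closure of the completion of $K$. Its residue characteristic is zero. In this section $v$ is fixed and omitted from the notation.

For $x,y\in\p^1(\C_v)$, with lifts $X,Y\in\C_v^2$ of maximum norm $1$, put $\delta(x,y)=-\log|X\wedge Y|\in[0,\infty]$. One has $\delta(x,z)\ge\min\{\delta(x,y),\delta(y,z)\}$.

Let $F$ be a homogeneous lift of $f$ whose largest coefficient has absolute value $1$. Let $\kappa\le1$ be the largest absolute value of a coefficient of $\det DF$. Define
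\[
r=-\log|\Res F|-\log\kappa,\qquad u(x)=-\log\|F(X)\|,\qquad \omega(x)=\log\kappa+2u(x).
\]
Then
\begin{equation}\label{eq:basic}
0\le u\le r,\qquad \delta(fx,fy)\ge\delta(x,y)-2r,\qquad u(x)=u(y)\ \text{ if }\ \delta(x,y)>r .
\end{equation}
The first assertion is the usual bound by the resultant. The other two follow from it and from the inequalities $|F(X)\wedge F(Y)|\le|X\wedge Y|$ and $\|F(X)-F(Y)\|\le\|X-Y\|$.

The spherical derivative of $f$ is $f^\#(x)=|\det DF(X)|/\|F(X)\|^2$. Factoring $\det DF$ gives
\begin{equation}\label{eq:der}
\log f^\#(x)=\omega(x)-\sum_c\delta(x,c).
\end{equation}

Let $G=\sum_{k\ge0}d^{-k-1}u\circ f^k$, so that $0\le G\le r$ and $u=dG-G\circ f$. Put
\[
\Gamma(x,y)=G(x)+G(y)+\frac{\log|\Res F|}{d(d-1)},\qquad
L=\log\kappa-\sum_cG(c)-\frac2d\log|\Res F| .
\]
The function $g=\delta-\Gamma$ is the Arakelov--Green function of $f$, and $L$ is DeMarco's expression \cite{De} for the Lyapunov exponent. The definitions give $L\le r$ and
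\begin{equation}\label{eq:cob}
\omega(x)-\sum_c\Gamma(x,c)=L+2G(x)-2G(fx).
\end{equation}

\subsection{The truncated energy.}
For an integer $n$ we write
\[
T=rn^{1/10},\qquad \delta_T=\min\{\delta,T\},\qquad \delta^T=\max\{\delta-T,0\}.
\]

\begin{lemma}\label{lem:hilbert}
Suppose $n$ is larger than an absolute constant. There are vectors $\nu_x$, $x\in\p^1(\C_v)$, in a real vector space with a positive semi-definite symmetric bilinear form, such that for all $x,y$
\[
\|\nu_x\|^2\le2T\qquad\text{and}\qquad \big|\langle\nu_x,\nu_y\rangle-\delta_T(x,y)+\Gamma(x,y)\big|\le 2r/n .
\]
\end{lemma}

Together with \eqref{eq:cob}, this yields
\begin{equation}\label{eq:trunc}
\omega(x)-\sum_c\delta_T(x,c)=L-\sum_c\langle\nu_x,\nu_c\rangle+2G(x)-2G(fx)+O(r/n).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:hilbert}]
If $r=0$, take $\nu_x=0$. Assume $r>0$. Extend $\delta$ to the Berkovich line, as the length of the common part of the segments joining the Gauss point to $x$ and to $y$. Let $\mu$ be the equilibrium measure of $f$, and put $U(x)=\int\delta(x,\cdot)\,d\mu$. By \cite[\S\S10.1--10.2]{BR}, $U$ is continuous on the Berkovich line, and on classical points
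\[
\Gamma(x,y)=U(x)+U(y)-\int U\,d\mu .
\]
In particular $U-G$ is constant on $\p^1(\C_v)$.

For signed measures set $\langle\alpha,\beta\rangle=\iint\delta_T\,d\alpha\,d\beta$. We have $\delta_T=\int_0^T\mathbf 1_{\{\delta>s\}}\,ds$. The relation $\delta>s$ is symmetric and transitive, so $\iint\mathbf 1_{\{\delta>s\}}\,d\alpha\,d\alpha$ is the sum of the squares of the masses of its classes. Hence the form is positive semi-definite. Take $\nu_x=[x]-\mu$, where $[x]$ is the Dirac mass. Since $0\le\delta_T\le T$, we get $\|\nu_x\|^2\le2T$.

If $x,y$ are classical and $\delta(x,y)\ge T$, then \eqref{eq:basic} gives $u(f^kx)=u(f^ky)$ for $k<(n^{1/10}-1)/2$. Thus $|G(x)-G(y)|\le r/n$ for large $n$. By continuity, $U$ oscillates by at most $r/n$ on each closed Berkovich disk $\{\delta(x,\cdot)\ge T\}$.

Now $U_T(x)=\int\delta_T(x,\cdot)\,d\mu$ equals $U(x')$, where $x'$ is the point at distance $T$ from the Gauss point on the segment leading to $x$, or $x'=x$ if this segment is shorter. Therefore $0\le U-U_T\le r/n$ everywhere. The second estimate follows from
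\[
\langle\nu_x,\nu_y\rangle=\delta_T(x,y)-U_T(x)-U_T(y)+\int U_T\,d\mu.\qedhere
\]
\end{proof}

\section{Distribution of the marked cycles.}\label{sec:global}

\subsection{The critical height.}
Let $h([x_0:\cdots:x_m])=\sum_v\log\max_i|x_i|_v$ be the height on $\p^m(K)$. The height of a polynomial or a rational map is that of its vector of coefficients. By Gauss's lemma, a root of a non-zero polynomial has height at most that of the polynomial. Put $\hat h_f=\lim d^{-k}h\circ f^k$ and $\hcrit(f)=\sum_c\hat h_f(c)$. The product formula gives
\begin{equation}\label{eq:R}
2d\,h(f)\le R:=\sum_vr_v\le(2d+2)\,h(f),\qquad |\hat h_f-h|\le Ch(f),
\end{equation}
and, for distinct $x,y\in\p^1(K)$,
\begin{equation}\label{eq:prod}
\sum_vg_v(x,y)=\hat h_f(x)+\hat h_f(y).
\end{equation}
A finite base change multiplies all such sums by its degree. We may thus assume that $\p^1(K)$ contains a cycle without critical points. Summing \eqref{eq:der} and \eqref{eq:cob} over this cycle and over all places, we obtain
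\[
\sum_vL_v=\hcrit(f).
\]

The next statement is Ingram's theorem \cite{I} over $K$. We repeat his argument, because we need an inequality that is uniform in $B$ and has no additive constant.

\begin{proposition}\label{prop:height}
There is $\gamma=\gamma(d)>0$ such that every admissible family satisfies $\sum_vL_v\ge2\gamma R>0$, after a finite base change and a conjugation.
\end{proposition}

By McMullen's theorem \cite[Corollary~2.3]{Mc}, there is $m_0=m_0(d)$ with the following property. Let $\sigma:\Rat_d\to\C^M$ be the morphism given by the elementary symmetric functions of the multipliers at the fixed points of $f^m$, for all $m\le m_0$. Then each fiber of $\sigma$ contains finitely many non-Latt\`es conjugacy classes.

\begin{lemma}\label{lem:normal}
After a finite base change and a conjugation, an admissible family satisfies $h(f)\le C\,h([1:\sigma(f)])$.
\end{lemma}

\begin{lemma}\label{lem:ingram}
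Let $\varphi\in K(z)$ have degree $e\ge2$ and a fixed point in $\p^1(K)$ of multiplier $\lambda$. Then $k\,h(\lambda)\le e^{k+1}\hcrit(\varphi)+C\,h(\varphi)$ for all $k\ge1$, where $C$ depends only on $e$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:height}]
Choose $f$ as in Lemma~\ref{lem:normal}, over a field containing the fixed points of $f^m$ for $m\le m_0$. Then $h(f)\le C\sum_\lambda h(\lambda)$, the sum being over their multipliers. We have $h(f^m)\le Ch(f)$ and $\hcrit(f^m)=m\,\hcrit(f)$. Lemma~\ref{lem:ingram} therefore gives
\[
k\,h(f)\le C_1d^{m_0(k+1)}\hcrit(f)+C_1h(f),
\]
with $C_1$ independent of $k$. Take $k\ge2C_1$ and use \eqref{eq:R}. Finally $h(f)>0$, because $f$ is not constant in $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
The flexible Latt\`es maps form a constructible subset of $\Rat_d$. By Noetherian induction, there is a constructible set $S$ of non-Latt\`es maps which meets every non-Latt\`es class in a finite non-empty set. The restriction of $\sigma$ to $S$ has finite fibers.

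Let $y$ be the ratio of two coefficients. The image under $(\sigma,y)$ of the part of $S$ where $y$ is defined is a finite union of locally closed sets, each with finite fibers over $\C^M$. Take finitely many equations for the closure of each of these sets. At every point $(\sigma_0,y_0)$ of the image, one of these equations $P$ satisfies $P(\sigma_0,y_0)=0$ and $P(\sigma_0,\cdot)\not\equiv0$. Otherwise the fiber over $\sigma_0$ would be infinite.

These properties persist over the algebraically closed extension $\bar K$ of $\C$. An admissible family is non-Latt\`es over $\bar K$, so it has a conjugate in $S(\bar K)$. Each ratio of coefficients of this conjugate is a root of a non-zero polynomial $P(\sigma(f),\cdot)$, with $P$ in a finite list depending only on $d$. Its height is thus at most $C\,h([1:\sigma(f)])$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ingram}]
We may assume $\lambda\ne0,1$ and extend $K$ as needed. There is a second fixed point, and all fixed points have height at most $h(\varphi)$. After a conjugation which multiplies $h(\varphi)$ by at most a constant, we have $\varphi(\infty)=\infty$ and
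\[
\varphi(z)=\lambda z\,\frac{\prod_{i=1}^{e-1}(1-\xi_iz)}{\prod_{i=e}^{2e-2}(1-\xi_iz)} .
\]
Some $\xi=\xi_i$ is non-zero, and $h(\xi)\le h(\varphi)$.

We use the following result, valid in residue characteristic zero (\cite[Lemma~8]{I}, based on \cite{BIJL}). If $|\lambda|_v<1$, then $\varphi$ has a critical value $y$ such that $0<|\varphi^k(y)|_v\max_i|\xi_i|_v\le|\lambda|_v^k$ for all $k\ge1$. Consequently, at every place,
\[
\sum_y\log^+|1/\varphi^k(y)|_v\ \ge\ k\log^+|1/\lambda|_v-\log^+|1/\xi|_v,
\]
where $y$ ranges over the critical values with $\varphi^k(y)\neq0$. Summing over $v$ gives $\sum_yh(\varphi^k(y))\ge k\,h(\lambda)-h(\varphi)$. It remains to replace $h$ by $\hat h_\varphi$ on the left, using \eqref{eq:R}.
\end{proof}

\subsection{Choice of a place.}
An \emph{arc} of a cycle $O$ of period $n$ is a set $\{z,fz,\ldots,f^{k-1}z\}$ with $z\in O$ and $0\le k\le n$.

\begin{proposition}\label{prop:place}
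Let $f$ be as in the conclusion of Proposition~\ref{prop:height}. Fix $p$ distinct marked cycles of periods $\ge N$, where $N$ is large in terms of $d$ and $p$. Then there is a place $v$ with $L\ge\gamma r>0$ at which each of these cycles $O$ has the following properties, where $n$ is its period and $T=rn^{1/10}$.
\begin{enumerate}
\item[(A)] For every arc $I$ of $O$,
\[
\sum_{z\in I}\Big(\omega(z)-\sum_c\delta_T(z,c)\Big)=|I|\,L+O(rn^{9/10}).
\]
\item[(B)] For each of the $p$ cycles $O'$ of period $n'\ge n$, including $O'=O$,
\[
\sum_{z\in O,\ z'\in O',\ z\ne z'}\delta^T(z,z')\le r\,n'\,n^{1/5}.
\]
\end{enumerate}
\end{proposition}

Fix $n$. For a function $\psi\ge0$ with finite support in $\p^1(K)$, set
\[
\cE_v(\psi)=\Big\|\sum_x\psi(x)\nu_x\Big\|^2+\sum_{x\neq y}\psi(x)\psi(y)\,\delta^T(x,y).
\]
Both terms are non-negative.

\begin{lemma}\label{lem:energy}
If $\psi$ is supported on periodic points, $\psi\le1$ and $\sum_x\psi(x)\le2n$, then $\sum_v\cE_v(\psi)\le12Rn^{11/10}$.
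\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:place}]
For $O,O'$ as in (B), let $\psi_{O,O'}$ be equal to $1$ on $O$, to $n/n'$ on $O'$, and to $0$ elsewhere. Choose a base point in $O$, and let $I_k$ be the arc with $k$ elements starting there. Define
\[
\Theta_v=\sum_O\Big(n^{-6/5}\sum_{O'}\cE_v(\psi_{O,O'})+n^{-17/10}\sum_k\cE_v(\mathbf 1_{I_k})\Big)\ge0 .
\]
Here $k$ ranges over the positive multiples of $\lceil\sqrt n\rceil$ up to $n$, and each energy is computed with the period $n$ of $O$. Lemma~\ref{lem:energy} gives $\sum_v\Theta_v\le12p(p+1)N^{-1/10}R$, which is less than $\gamma R$ for large $N$. Since $\sum_vL_v\ge2\gamma R$, some place satisfies
\[
r_v\ge L_v>\gamma r_v+\Theta_v .
\]
At this place $r>0$ and $\Theta_v\le r$. In particular $\cE_v(\psi_{O,O'})\le rn^{6/5}$, which implies (B).

We also have $\cE_v(\mathbf 1_{I_k})\le rn^{17/10}$ for the above values of $k$. By the Cauchy--Schwarz inequality, for each critical point $c$,
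\[
\Big|\sum_{z\in I_k}\langle\nu_z,\nu_c\rangle\Big|\le(rn^{17/10})^{1/2}(2T)^{1/2}=\sqrt2\,rn^{9/10}.
\]
Each single term has absolute value at most $2T$, so this sum is $O(rn^{9/10})$ for every $k\le n$. The indicator function of an arc is a signed sum of at most three functions $\mathbf 1_{I_k}$. Summing \eqref{eq:trunc} over the arc now gives (A).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
Expand the norm and apply Lemma~\ref{lem:hilbert}. Since $g=\delta_T+\delta^T-\Gamma$, we get
\[
\cE_v(\psi)\le\sum_{x\ne y}\psi(x)\psi(y)g_v(x,y)+2r_vn^{1/10}\cdot2n+\frac{2r_v}{n}(2n)^2 .
\]
By \eqref{eq:prod}, the first term sums to zero over all places.
\end{proof}

\section{Trapping of cycles with bounded multiplier.}\label{sec:trap}

Let $Z$ be a finite union of marked cycles, and let $t$ be a local coordinate on $B$ centered at $v$.

\begin{definition}\label{def:trap}
A cycle $(z_i)_{i\in\Z/n\Z}$ in $Z$, with $f(z_i)=z_{i+1}$, is \emph{trapped} at $v$ if for small $t\ne0$ there are complex M\"obius maps $M_{i,t}$ with $M_{i,t}(0)=z_i(t)$ such that, as $t\to0$:
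\begin{enumerate}
\item $M_{i+1,t}^{-1}\circ f_t\circ M_{i,t}$ converges locally uniformly on $\C$ to a polynomial $P_i$ of degree $e_i\ge1$, and $\prod_ie_i\ge2$;
\item $M_{i,t}^{-1}(z(t))\to\infty$ for every $z\in Z\setminus\{z_i\}$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:trap}
Take $v$ as in Proposition~\ref{prop:place}, and let $Z$ be the union of the $p$ cycles. If $N$ is large in terms of $d$ and $p$, each of these cycles whose multiplier has no pole at $v$ is trapped at $v$.
\end{proposition}

Fix such a cycle $O=(z_i)$, of period $n$ and multiplier $\rho$. For $s\in\R$ put
\[
\phi_i(s)=s-\omega(z_i)+\sum_c\min\{s,\delta(z_i,c)\}.
\]
These functions will describe the action of $f$ on small disks around the points $z_i$.

\begin{lemma}\label{lem:fixed}
There are rational numbers $s_i$, $i\in\Z/n\Z$, such that $s_{i+1}=\phi_i(s_i)$ for all $i$, and $\delta(z_i,c)\ge s_i$ for some $i$ and some critical point $c$.
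\end{lemma}

We must show that all the $s_i$ are large. For each critical point $c$, choose a point $z(c)\in O$ which maximizes $\delta(\cdot,c)$. As in the work of Denker, Przytycki and Urba\'nski \cite{DPU}, these closest approaches are treated separately from the others.

\begin{lemma}\label{lem:visits}
Distinct points $z,z'\in O$ satisfy $\delta^T(z,z')\le4rn^{3/5}$. For each critical point $c$,
\[
\sum_{z\in O\setminus\{z(c)\}}\delta^T(z,c)\le2rn^{9/10}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:trap}]
\emph{The $s_i$ are large.} Shift the indices so that $s_0=\min_is_i$, and put $\tau=\max\{s_0,rn^{9/10}\}$. Let $0\le i_1\le\cdots\le i_{2d-2}<n$ be the indices of the points $z(c)$. With $s^+=\max\{s,0\}$, we have $\min\{s,\delta\}\le\delta_T+\min\{s^+,\delta^T\}$. Add the equalities $s_{i+1}=\phi_i(s_i)$ for $0\le i<k$. By (A) and Lemma~\ref{lem:visits},
\begin{equation}\label{eq:climb}
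s_k\le s_0-kL+Crn^{9/10}+\sum_{l:\ i_l<k}s_{i_l}^+\qquad(0\le k\le n).
\end{equation}
Since $L>0$, this gives $s_{i_l}^+\le C\tau+\sum_{l'<l}s^+_{i_{l'}}$. By induction on $l\le 2d-2$, we get $\sum_ls_{i_l}^+=O(\tau)$.

Now take $k=n$ in \eqref{eq:climb}. As $s_n=s_0$, we obtain $\gamma rn\le nL=O(\tau)$. For large $n$ this forces $\tau=s_0$. Hence there is $\e=\e(d)>0$ such that
\[
s_i\ge\e rn\qquad\text{for all }i.
\]

\emph{The rescaling limit.} Let $D_i=\{x\in\p^1(\C_v):\delta(x,z_i)\ge s_i\}$. Choose $A_i\in\mathrm{PGL}_2(K)$ preserving $\delta$ with $A_i(0)=z_i$, and put
\[
M_i(x)=A_i(t^{s_i}x),\qquad f_i=M_{i+1}^{-1}\circ f\circ M_i .
\]
The coefficients of these maps are convergent Laurent series in a root of $t$, and $M_i$ sends the closed unit disk of $\C_v$ onto $D_i$.

Since $s_i>2r$, \eqref{eq:basic} shows that $\omega$ is constant on $D_i$ and that $|A_{i+1}^{-1}\circ f|<1$ on $D_i$. So $f_i$ has no pole in the closed unit disk. On $D_i$ we have $\delta(x,c)\ge\min\{s_i,\delta(z_i,c)\}$, with equality for all $c$ at once when $M_i^{-1}(x)$ avoids finitely many residue classes. By \eqref{eq:der},
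\[
\log\sup_{|x|\le1}|f_i'(x)|=s_{i+1}-s_i+\omega(z_i)-\sum_c\min\{s_i,\delta(z_i,c)\}=0 .
\]
As $f_i(0)=0$ and the residue characteristic is zero, the power series $f_i$ has Gauss norm $1$. In particular $f(D_i)\subset D_{i+1}$. The reduction of $f_i$ is a non-constant polynomial $P_i$, and $\deg P_i'$ is the number of critical points in $D_i$. By Lemma~\ref{lem:fixed}, some $P_i$ has degree at least $2$.

Write $f_i$ in lowest terms, with denominator equal to $1$ at the origin. The denominator has no zero in the closed unit disk, so it reduces to $1$, and the numerator reduces to $P_i$. This proves condition (1) of Definition~\ref{def:trap}.

\emph{The other marked points.} Condition (2) will follow if $D_i\cap Z=\{z_i\}$. By Lemma~\ref{lem:visits}, $D_i$ contains no other point of $O$ when $n$ is large. Two of these disks are either disjoint or nested, so they are pairwise disjoint.

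Suppose that another cycle $O'\subset Z$, of period $n'$, meets some $D_i$. Then every point of $O'$ lies in one of the disks, and $n$ divides $n'$. Property (B) gives $n'(\e rn-T)\le rn'n^{1/5}$, which is false for large $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fixed}]
Each $\phi_i$ is continuous and piecewise affine with integer coefficients. Its left derivative at $s$ is $1$ plus the number of critical points with $\delta(z_i,c)\ge s$. Let $\Phi=\phi_{n-1}\circ\cdots\circ\phi_0$. Then $\Phi(s)-s$ is non-decreasing and tends to $-\infty$ as $s\to-\infty$. If $\rho\neq0$, it equals $-\log|\rho|\ge0$ for large $s$, by \eqref{eq:der}. If $\rho=0$, it tends to $+\infty$.

So $\Phi$ has a smallest fixed point $s_0$, and its left derivative there is greater than $1$. Hence $s_0$ is rational, and its successive images $s_i$ have the required properties.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:visits}]
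Suppose $\delta^T(z,z')>4rn^{3/5}$. The ordered pairs $(f^kz,f^kz')$ with $0\le k\le n^{3/5}$ are distinct, and each satisfies $\delta^T>2rn^{3/5}$ by \eqref{eq:basic}. This contradicts (B) for $O'=O$.

For $s\ge0$, let $m(s)$ be the number of $z\in O\setminus\{z(c)\}$ with $\delta^T(z,c)>s$. Any two points among these and $z(c)$ satisfy $\delta^T>s$. Thus $m(s)=0$ for $s\ge4rn^{3/5}$, and $\int_0^\infty m(s)^2ds\le rn^{6/5}$ by (B). The sum to be estimated equals $\int_0^\infty m(s)\,ds$, which is at most $(4rn^{3/5}\cdot rn^{6/5})^{1/2}$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{Invariant quadratic differentials.}\label{sec:quad}

From now on, absolute values are complex moduli.

\subsection{Relations between multipliers.}
Let $f$ be a complex rational map of degree $d$, and let $Z$ be a finite union of cycles $O_j$ with multipliers $\rho_j$. The push-forward of a quadratic differential $q=Q(x)\,dx^2$ is
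\[
f_*q=\sum_{f(x)=y}\frac{Q(x)}{f'(x)^2}\,dy^2 .
\]
Let $\cQ(f,Z)$ be the space of meromorphic quadratic differentials on $\p^1$ such that
\[
f_*q=q\qquad\text{and}\qquad\operatorname{div}(q)\ge\Crit(f)-2Z,
\]
where $\Crit(f)$ is the critical divisor. For such a $q$, the coefficient of $dx^2/(x-z)^2$ at $z\in Z$ does not depend on the coordinate. By invariance it takes the same value $a_j(q)$ at all points of $O_j$, and $a_j(q)=0$ if $\rho_j=0$.

Choose a coordinate in which $\infty$ is not in $Z$, is not fixed, and is neither a critical point nor a critical value. Near the point $(f,(z)_{z\in Z})$ of $\Rat_d\times\C^Z$, consider the following functions of $(\varphi,(x_z))$:
\[
E_z=\varphi(x_z)-x_{f(z)},\qquad
m_j=\begin{cases}\prod_{z\in O_j}\varphi'(x_z)&\text{if }\rho_j\ne0,\\ \varphi'(x_{c_j})&\text{if }\rho_j=0.\end{cases}
\]
In the second case, $c_j$ is a chosen critical point in $O_j$.

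\begin{lemma}\label{lem:relation}
Suppose that $\sum_z\beta_z\,dE_z+\sum_j\alpha_j\,dm_j=0$ at $(f,(z)_{z\in Z})$, with $(\alpha,\beta)\neq0$. Then there is a non-zero $q\in\cQ(f,Z)$ with $a_j(q)=\alpha_j\rho_j$ for all $j$.
\end{lemma}

\begin{proof}
If $\rho_j\neq0$, put $\eta_z=\alpha_j\rho_j/f'(z)$ for $z\in O_j$. If $\rho_j=0$, put $\eta_{c_j}=\alpha_j$, and $\eta_z=0$ at the other points of $O_j$. In both cases $\eta_zf'(z)=\alpha_j\rho_j$ on $O_j$. The relation says that
\begin{align}
\sum_z\big(\beta_z\dot f(z)+\eta_z\dot f'(z)\big)&=0&&\text{for all }\dot f\in T_f\Rat_d,\label{eq:rel1}\\
\beta_zf'(z)+\eta_zf''(z)&=\beta_{z^-}&&\text{for all }z\in Z,\label{eq:rel2}
\end{align}
where $z^-$ is the preimage of $z$ in $Z$. Define
\[
W(x)=\sum_{z\in Z}\Big(\frac{\beta_z}{x-z}+\frac{\eta_z}{(x-z)^2}\Big)\not\equiv0,\qquad Q=f'W,\qquad q=Q\,dx^2 .
\]

The space $T_f\Rat_d$ is spanned by the functions $1$, $(x-b)^{-1}$ and $(x-b)^{-2}$, where $b$ ranges over the $d$ simple poles of $f$. So \eqref{eq:rel1} says that $W=O(x^{-2})$ at infinity and that $W(b)=W'(b)=0$ for each $b$. It follows that $q$ is holomorphic at $\infty$ and at the poles of $f$, and that $\operatorname{div}(q)\ge\Crit(f)-2Z$. Computing the polar parts with \eqref{eq:rel2}, we find
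\[
Q(x)=\sum_j\sum_{z\in O_j}\Big(\frac{\alpha_j\rho_j}{(x-z)^2}+\frac{\beta_{z^-}}{x-z}\Big).
\]
For generic $y$, the residue theorem applied to $W(x)\,dx/(f(x)-y)$ gives
\[
\sum_{f(x)=y}\frac{W(x)}{f'(x)}=\sum_{z\in Z}\Big(\frac{\beta_z}{y-f(z)}+\frac{\eta_zf'(z)}{(y-f(z))^2}\Big)=Q(y).
\]
This is the equality $f_*q=q$.
\end{proof}

\subsection{Cancellation near a trapped cycle.}
For $q\in\cQ(f,Z)$ put
\[
\Lambda(q)=\sum_{j:\ \rho_j\ne0}|a_j(q)|\log|\rho_j| .
\]

\begin{proposition}\label{prop:noq}
Let $f$ be a family, $Z$ a finite union of marked cycles, and $O_j\subset Z$ a cycle trapped at $v$. Let $t_k\to0$ with $t_k\neq0$, and let $C_0\ge0$. Then there is no sequence of non-zero $q_k\in\cQ(f_{t_k},Z(t_k))$ with $\Lambda(q_k)\le C_0|a_j(q_k)|$ for all $k$.
\end{proposition}

The proof uses the following form of Epstein's comparison of masses \cite{E}. We write $|q|=|Q|\,dA$, where $dA$ is the Euclidean area.

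\begin{lemma}\label{lem:flux}
Let $f$ be a complex rational map, let $q\in\cQ(f,Z)$ be non-zero, and put $\theta=\arg(q/f^*q)$. Then
\[
\int_{\p^1}(1-\cos\theta)\,|q|=2\pi\Lambda(q).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:noq}]
Suppose such a sequence exists. Use the notation of Definition~\ref{def:trap}, and put $f_{i,k}=M_{i+1,t_k}^{-1}\circ f_{t_k}\circ M_{i,t_k}$. The poles of $q_k$ lie in $Z(t_k)$ and have order at most two. Therefore
\[
M_{i,t_k}^*q_k=\frac{H_{i,k}(x)}{x^2\Delta_{i,k}(x)^2}\,dx^2,\qquad
\Delta_{i,k}(x)=\prod_{z\in Z\setminus\{z_i\}}\Big(1-\frac{x}{M_{i,t_k}^{-1}(z(t_k))}\Big),
\]
where $H_{i,k}$ is a non-zero polynomial of degree at most $2|Z|$, and $H_{i,k}(0)=a_j(q_k)$. By condition (2), $\Delta_{i,k}\to1$.

Let $\|H_{i,k}\|\ge|a_j(q_k)|$ be the largest modulus of a coefficient of $H_{i,k}$. Along a subsequence, $H_{i,k}/\|H_{i,k}\|$ converges for every $i$ to a non-zero polynomial $H_i$. Let $b_i\ge0$ be its degree. The condition on $\operatorname{div}(q_k)$ shows that $H_{i,k}/f'_{i,k}$ is holomorphic on any given disk once $k$ is large. By Hurwitz's theorem $P_i'$ divides $H_i$, so that
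\begin{equation}\label{eq:deg}
b_i\ge e_i-1 .
\end{equation}

Put $\tilde q_i=H_i(x)\,dx^2/x^2$ and $\theta_i=\arg(\tilde q_i/P_i^*\tilde q_{i+1})$. Multiplication by positive constants does not change arguments. Hence, in the coordinate given by $M_{i,t_k}$, the cosine of $\arg(q_k/f_{t_k}^*q_k)$ converges to $\cos\theta_i$ outside a finite set. Lemma~\ref{lem:flux} and Fatou's lemma yield
\[
\int_\C(1-\cos\theta_i)\,|\tilde q_i|\le\liminf_k\frac{2\pi\Lambda(q_k)}{\|H_{i,k}\|}\le2\pi C_0 .
\]

As $x\to\infty$, the function $\tilde q_i/P_i^*\tilde q_{i+1}$ is asymptotic to a non-zero multiple of $x^{b_i-e_ib_{i+1}}$. If this exponent is not zero, the mean of $1-\cos\theta_i$ on large circles tends to $1$. The density of $|\tilde q_i|$ is asymptotic to a positive multiple of $|x|^{b_i-2}$ with $b_i\ge0$, so the integral would then diverge.

Thus $b_i=e_ib_{i+1}$ for all $i\in\Z/n\Z$. Since $\prod_ie_i\ge2$, every $b_i$ is zero. By \eqref{eq:deg} every $e_i$ is then $1$, a contradiction.
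\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flux}]
Let $Z'\subset Z$ be the set of double poles of $q$. It is a union of cycles and contains no critical point. In a coordinate where $\infty\notin Z$, let $V_\e$ be the complement of the disks of radius $\e$ around the points of $Z'$. The change of variables $y=f(x)$ and the equality $f_*q=q$ give
\[
\int_{f^{-1}(V_\e)}e^{i\theta}|q|=\int_{V_\e}\frac{|Q(y)|}{Q(y)}\sum_{f(x)=y}\frac{Q(x)}{f'(x)^2}\,dA(y)=\int_{V_\e}|q| .
\]
Hence
\[
\int_{f^{-1}(V_\e)}(1-\cos\theta)\,|q|=\int_{f^{-1}(V_\e)}|q|-\int_{V_\e}|q| .
\]

Near $z\in Z'\cap O_j$, the complement of $f^{-1}(V_\e)$ lies between two disks of radii $(1+O(\e))\,\e/|f'(z)|$ centered at $z$. This point contributes $2\pi|a_j(q)|\log|f'(z)|+o(1)$ to the right-hand side. At the points of $f^{-1}(Z')\setminus Z'$ the differential $q$ is holomorphic, and they contribute $o(1)$. Let $\e\to0$ and apply monotone convergence on the left.
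\end{proof}

\section{Transversality and rigidity.}\label{sec:proofs}

Let $N(d,p)$ be large enough for Propositions~\ref{prop:place} and~\ref{prop:trap} to apply to any collection of at most $\max\{p,2d-1\}$ cycles, and put $N(d)=N(d,4d-4)$.

We shall twice produce families in the following way. Suppose a constructible set maps algebraically to $\Rat_d$, and its image meets infinitely many non-Latt\`es classes. Then it contains an irreducible locally closed curve with the same property. The smooth projective model of this curve carries an admissible family.

\subsection{Proof of Theorem~\ref{thm:trans}.}
The points of $\Per(\un,\uw)$ where the differentials of \eqref{eq:per} are dependent form a Zariski closed set, invariant under conjugation. If the theorem fails, this set yields an admissible family with $p$ marked cycles of constant multipliers $w_j$.

Apply Propositions~\ref{prop:height}, \ref{prop:place} and~\ref{prop:trap}. We obtain a place $v$ at which all $p$ cycles are trapped. For each small $t\ne0$, Lemma~\ref{lem:relation} provides a non-zero $q_t\in\cQ(f_t,Z(t))$. Along some sequence $t_k\to0$, the maximum of the numbers $|a_l(q_{t_k})|$ is attained at a fixed index $j$. Then
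\[
\Lambda(q_{t_k})\le|a_j(q_{t_k})|\sum_l\log^+|w_l| ,
\]
which contradicts Proposition~\ref{prop:noq}.\qed

\subsection{Proof of Theorem~\ref{thm:blow}.}
The conclusion is not affected by base change or conjugation. A rational map in characteristic zero has cycles of arbitrarily large period, so we may mark further cycles and assume $p\ge2d-1$. Let $v$ be the place given by Propositions~\ref{prop:height} and~\ref{prop:place}.

Suppose that the multipliers of $2d-2$ of the cycles, say $O_1,\ldots,O_{2d-2}$, have no pole at $v$. These cycles are trapped, by Proposition~\ref{prop:trap}. Let $O_0$ be another one of the $p$ cycles, and put $Z=O_0\cup\cdots\cup O_{2d-2}$. If $\rho_j\equiv0$, choose a critical point $c_j\in O_j$ of $f$. The other multipliers do not vanish for small $t\ne0$.

Fix such a $t$. The $|Z|+2d-1$ forms $dE_z$, $dm_j$ are defined on a space of dimension $|Z|+2d+1$. They all vanish on the three-dimensional space of infinitesimal conjugations, so they are linearly dependent. Lemma~\ref{lem:relation} gives a non-zero $q_t\in\cQ(f_t,Z(t))$; write $a_j=a_j(q_t)$. Evaluating the linear relation on the tangent vector to the family, we get
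\begin{equation}\label{eq:balance}
\sum_{j:\ \rho_j\not\equiv0}a_j\,\frac{t\rho_j'(t)}{\rho_j(t)}=0 .
\end{equation}

If $\rho_0$ has no pole at $v$, all the cycles in $Z$ are trapped and all their multipliers are bounded. We then contradict Proposition~\ref{prop:noq} as in the previous proof.

Assume therefore that $\rho_0$ has a pole. Put $A=\max_{j\ge1}|a_j|$, and omit from the sums below the indices with $\rho_j\equiv0$. Let $k_j=\ord_v\rho_j$, so that $k_0<0\le k_j$ for $j\ge1$. As $t\to0$,
\[
t\rho_j'/\rho_j=k_j+O(|t|),\qquad \log|\rho_j|=-k_j\log|t|^{-1}+O(1),
\]
with constants depending on the family. By \eqref{eq:balance},
\[
|k_0||a_0|-\sum_{j\ge1}k_j|a_j|\le O\big(|t|\,(A+|a_0|)\big).
\]
This shows first that $|a_0|=O(A)$, and then that
\[
\Lambda(q_t)=\Big(|k_0||a_0|-\sum_{j\ge1}k_j|a_j|\Big)\log|t|^{-1}+O(A)\le C_0A
\]
for a constant $C_0\ge0$ independent of $t$. Along some sequence tending to $0$, we have $A=|a_j|$ for a fixed $j\ge1$. Since $O_j$ is trapped, this contradicts Proposition~\ref{prop:noq}.\qed

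\subsection{Proof of Theorem~\ref{thm:length} and of its corollary.}
As in \cite{JX}, we treat a map and its complex conjugate as independent variables. Let $X$ be the complex variety of maps of degree $d$ with distinct marked cycles of periods $n_1,\ldots,n_{4d-4}$. Consider
\[
Y=\{(x,\tilde x)\in X\times X:\ \rho_j(x)\,\rho_j(\tilde x)=\ell_j^2\ \text{ for all }j\},
\]
and let $\mathcal Y\subset\cM_d$ be the set of non-Latt\`es classes represented by first coordinates of points of $Y$. If the cycles of $x\in X$ have lengths $\ell_j$, then $(x,\bar x)\in Y$. So it is enough to prove that $\mathcal Y$ is finite.

If it is infinite, we obtain two families $f$ and $\tilde f$ over one curve, with $f$ admissible. Each has $4d-4$ distinct marked cycles, and their multipliers satisfy $\rho_j\tilde\rho_j=\ell_j^2$. By Theorem~\ref{thm:blow}, there is a point $v$ at which at least
\[
(4d-4)-(2d-3)=2d-1
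\]
of the $\rho_j$ have a pole. The corresponding functions $\tilde\rho_j=\ell_j^2/\rho_j$ vanish at $v$. For $t$ close to $v$, the map $\tilde f_t$ therefore has $2d-1$ distinct attracting cycles. This is impossible, because by Fatou's theorem each of them attracts one of the $2d-2$ critical points. Theorem~\ref{thm:length} follows.

Finally, let $k=\Q(\ell_1,\ldots,\ell_{4d-4})$. The finite set $\mathcal Y$ is invariant under $\mathrm{Aut}(\C/k)$, so it is contained in $\cM_d(\bar k)$. Every point of $\cM_d(\bar k)$ lifts to $\Rat_d(\bar k)$, which proves the corollary.\qed

\end{document}
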